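\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=4pt}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bn}{\mathbf n}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\be}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
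\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Compact Dupin Hypersurfaces with Constant Lie Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a compact proper Dupin hypersurface with four principal
curvatures is Lie equivalent to an isoparametric hypersurface if and only
if its Lie curvature is constant. This settles a conjecture of Cecil, Chi
and Jensen for four principal curvatures and all multiplicities. For six
principal curvatures of multiplicity one, we obtain the same conclusion
when the Lie curvatures have their isoparametric values. The proofs attach
to the hypersurface a Codazzi tensor for a Weyl connection. Its
integrability condition produces a symmetric bilinear form, and we show
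that this form vanishes.
\end{abstract}
\maketitle

\section{Introduction}

Pinkall \cite{Pinkall85} placed Dupin hypersurfaces in the setting of Lie
sphere geometry. A hypersurface of \(S^{n+1}\) is \emph{proper Dupin} if
the number \(g\) of its distinct principal curvatures is constant and each
of them is constant along its own principal foliation. Isoparametric
hypersurfaces have this property, and so do their images under Lie sphere
transformations. Thorbergsson \cite{Th83} showed that
\(g\in\{1,2,3,4,6\}\) for compact embedded proper Dupin hypersurfaces.
Cecil and Ryan conjectured that all of these are Lie equivalent to
isoparametric hypersurfaces. This holds for \(g\le3\); see \cite{CR15} and
Miyaoka \cite{Mi84}. It was disproved for \(g=4\) by Pinkall and
Thorbergsson \cite{PT89}, and for \(g=4,6\) by Miyaoka and Ozawa
\cite{MO89}.

The counterexamples are detected by the \emph{Lie curvatures}, that is, the
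cross-ratios of the principal curvatures. These functions are Lie invariant
\cite{Mi89a}, and they are not constant in the counterexamples. Cecil, Chi
and Jensen \cite{CCJ07b} therefore conjectured that \emph{a compact
connected proper Dupin hypersurface with \(g=4\) or \(g=6\) and constant Lie
curvatures is Lie equivalent to an isoparametric hypersurface}. For \(g=4\),
we prove the conjecture.

\begin{maintheorem}[Theorem~\ref{thm:four} below]\label{thm:A}
Let \(M\) be a compact connected proper Dupin hypersurface embedded in
\(S^{n+1}\), with four principal curvatures. Then \(M\) is Lie equivalent
to an isoparametric hypersurface if and only if its Lie curvature is
constant.
\end{maintheorem}

Theorem~\ref{thm:A} was proved by Cecil and Jensen \cite{CJ00} and by Cecil,
Chi and Jensen \cite{CCJ07a} when one of the multiplicities equals one. To
our knowledge, all other multiplicities were open. Miyaoka
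\cite{Mi89a,Mi89b} obtained the conclusion for \(g=4,6\) under an additional
hypothesis on the intersections of leaves. The stronger condition that the
M\"obius curvatures be constant was treated by Li, Qing and Wang
\cite{LQW17}. For \(g=6\), our method gives the following result.

\begin{maintheorem}[Theorem~\ref{thm:six} below]\label{thm:B}
Let \(M\) be a compact connected proper Dupin hypersurface embedded in
\(S^7\), with six principal curvatures. Then \(M\) is Lie equivalent to an
isoparametric hypersurface if and only if its Lie curvatures are constant
and equal to those of an isoparametric hypersurface.
\end{maintheorem}

Theorem~\ref{thm:B} is only part of the conjecture for \(g=6\). In that case
the multiplicities are all one or all two \cite{GH87}. We do not treat
multiplicity two, and we do not consider other constant values of the Lie
curvatures.

The strategy has a parallel in the work of Jiang, Liu and Pei \cite{JLP26} on
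\(\delta\)-derivations of simple Lie algebras. They observe that a
\(\delta\)-derivation is a Codazzi form for a connection which is not flat
\cite[Remark~2.9]{JLP26}. Differentiating the equation once more gives an
algebraic identity. This identity controls a symmetric bilinear map, whose
vanishing forces rigidity \cite[Lemmas~2.3 and~2.5, Theorem~2.7]{JLP26}.
The vanishing is proved on root spaces, by differentiating the components
already known to be zero \cite[Proposition~2.6]{JLP26}.

Our proof has similar steps, with the principal distributions in place of the root
spaces; the theorems of \cite{JLP26} are not used. Constancy of the Lie
curvatures gives a connection on a line bundle and two exact forms with
values in the associated vector bundle. Their integrability condition
yields a Codazzi tensor with constant eigenvalues and a symmetric bilinear
form \(\varphi\) (Lemma~\ref{lem:codazzi}). If \(\varphi=0\), then \(M\) is
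Lie equivalent to an isoparametric hypersurface
(Theorem~\ref{thm:reduction}). Differentiating the vanishing blocks and
taking traces expresses the norm of \(\varphi\) as a divergence
(Proposition~\ref{prop:laplace}). Unless \(n=4\), this divergence has the
wrong conformal weight to be integrated. We overcome this by a mapping
degree argument when the multiplicities differ (Lemma~\ref{lem:degree}),
and by a choice of test functions when they agree.

Section~\ref{sec:obstruction} constructs \(\varphi\) and proves the
identities valid for every \(g\). Section~\ref{sec:four} proves
Theorem~\ref{thm:A}, and Section~\ref{sec:six} proves Theorem~\ref{thm:B}.

\section{The obstruction form}\label{sec:obstruction}

From now on, \(x:M\to S^{n+1}\) is a compact connected embedded proper Dupin
hypersurface with unit normal \(\xi\), principal curvatures
\(k_1>\dots>k_g\), \(g\ge3\), and constant Lie curvatures. We write \(E_i\)
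for the principal distributions, \(m_i\) for their ranks, and \(\Pi_i\) for
the projections onto them. The leaves of \(E_i\) are spheres. We refer to
\cite{Cecil08,CR15} for this fact and for Lie sphere geometry.

Give \(V=\R^{n+2}\oplus\R^2\) the form \(\langle\ ,\ \rangle\) which is
Euclidean on the first summand and negative Euclidean on the second. The
Legendre lift of \(M\) is the field of null planes \(\cL\) spanned by
\(\bx=(x,1,0)\) and \(\bn=(\xi,0,1)\). The \(i\)-th curvature sphere is the
line spanned by \(k_i\bx+\bn\), and this vector is constant along \(E_i\).
Two hypersurfaces are Lie equivalent if their Legendre lifts differ by an
element of \(O(V)\).

\subsection{The Codazzi equation}

Choose real constants \(\lambda_1,\dots,\lambda_g\) with the same
cross-ratios as \(k_1,\dots,k_g\). A projective map of a line is determined
by three points. Hence \(\cL\) has a global frame \(\by_0,\by_1\), unique up
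to a common factor, such that
\[
K_i=\by_1-\lambda_i\by_0
\]
spans the \(i\)-th curvature sphere for every \(i\). For instance, one may
require \(K_3=k_3\bx+\bn\). Define a \(1\)-form \(\mu\) and a \(2\)-form
\(F\) by
\[
dK_i(X)=\mu(X)K_i\quad(X\in E_i),\qquad F=d\mu .
\]
Since \(K_i\) is a multiple of \(k_i\bx+\bn\), the form \(\mu\) is exact on
each leaf of \(E_i\).

Multiplying the frame by \(e^\rho\) replaces \(\mu\) by \(\mu+d\rho\). A
quantity has \emph{weight} \(w\) if it is then multiplied by \(e^{w\rho}\).
On scalar or \(V\)-valued functions of weight \(w\), put \(D=d-w\mu\).
This connection has curvature \(-wF\). Let \(A=\sum_i\lambda_i\Pi_i\) and
\(\be=D\by_0\). The definition of \(\mu\) says that
\begin{equation}\label{eq:exact}
D\by_0=\be,\qquad D\by_1=\be\circ A .
\end{equation}
The vector \(\by_0\) never spans a curvature sphere. Thus, for
\(X\in E_i\), the vector \(\be(X)\) is a nonzero multiple of \(d\bx(X)\)
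modulo \(\cL\). It follows that \((X,Y)=\langle\be(X),\be(Y)\rangle\) is a
Riemannian metric of weight two for which the \(E_i\) are orthogonal. All
norms, traces and integrals refer to this metric. We use it to identify
symmetric forms with endomorphisms.

The bundle \(\cN=\be(TM)^\perp\) has signature \((2,2)\) and contains
\(\cL\). Define a connection \(\nabla\) on \(TM\) and an \(\cN\)-valued
tensor \(\II\) by
\[
D_X\bigl(\be(Y)\bigr)=\be(\nabla_XY)+\II(X,Y).
\]
On tensors of weight \(w\), put \(D=\nabla-w\mu\). The metric is
\(D\)-parallel.

\begin{definition}
The \emph{obstruction form} is the symmetric bilinear form \(\varphi\) which
vanishes on each \(E_i\times E_i\) and satisfies
\[
\varphi(X,Y)=\frac{F(X,Y)}{\lambda_i-\lambda_j}
\qquad(X\in E_i,\ Y\in E_j,\ i\ne j).
\]
Its restriction to \(E_i\times E_j\) is denoted by \(\varphi_{ij}\).
\end{definition}

Put \(T_X=D_XA\) and \(T(X,Y,W)=(T_XY,W)\). We write \(T_{ijk}\) for the
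restriction of \(T\) to \(E_i\times E_j\times E_k\).

\begin{lemma}\label{lem:codazzi}
The connection \(\nabla\) is torsion-free, and the following hold.
\begin{enumerate}
\item The tensor \(T\) is totally symmetric. It vanishes if two arguments
lie in the same \(E_i\).
\item For sections \(Y\) of \(E_j\) and \(W\) of \(E_k\), with \(j\ne k\),
\begin{equation}\label{eq:Gamma}
(\nabla_XY,W)=\frac{T(X,Y,W)}{\lambda_j-\lambda_k}.
\end{equation}
In particular, \(E_i\) and \(E_i^\perp\) are parallel along \(E_i\).
\item The form \(F\) vanishes on each \(E_i\times E_i\), and
\begin{equation}\label{eq:II-mixed}
\II(X,Y)=\varphi(X,Y)K_i\qquad(X\in E_i,\ Y\in E_i^\perp).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Take the covariant exterior derivatives of the equations \eqref{eq:exact}.
The components in \(\be(TM)\) show that \(\nabla\) is torsion-free and that
\(T_XY=T_YX\). The components in \(\cN\) are
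\begin{equation}\label{eq:skew}
\begin{aligned}
\II(X,Y)-\II(Y,X)&=-F(X,Y)\by_0,\\
\II(X,AY)-\II(Y,AX)&=-F(X,Y)\by_1.
\end{aligned}
\end{equation}
For \(X\in E_i\) and \(Y\in E_j\), they give
\((\lambda_j-\lambda_i)\II(X,Y)=-F(X,Y)K_i\), which proves (iii).
Differentiating \(AY=\lambda_jY\) gives \(T_XY=(\lambda_j-A)\nabla_XY\).
Since \(T_X\) is self-adjoint, (i) and (ii) follow.
\end{proof}

Thus \(\nabla\) is a Weyl connection, \(A\) is a Codazzi tensor for it, and
\(\varphi=0\) if and only if \(F=0\). Let \(R\) be the curvature of
\(\nabla\), and let \(D^\perp\) denote the \(\cN\)-component of \(D\).
Applying the curvature \(-F\) of \(D\) to \(\be(W)\), we obtain
\begin{gather}
\begin{aligned}
&(R(X,Y)W,W')+F(X,Y)(W,W')\\
&\qquad=\langle\II(Y,W),\II(X,W')\rangle-\langle\II(X,W),\II(Y,W')\rangle,
\end{aligned}\label{eq:gauss}\\
(D^\perp_X\II)(Y,W)=(D^\perp_Y\II)(X,W).\label{eq:codazzi-II}
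\end{gather}

Choose sections \(\bz_0,\bz_1\) of \(\cN\), of weight \(-1\), which span a
null plane and satisfy \(\langle\bz_a,\by_b\rangle=-\delta_{ab}\). For
\(\lambda\in\R\), put
\[
\bz(\lambda)=\bz_0+\lambda\bz_1,\qquad
B^\lambda(X,Y)=\langle\II(X,Y),\bz(\lambda)\rangle .
\]
The form \(B^\lambda\) has weight zero and is affine in \(\lambda\). Its
restriction \(B_i^\lambda\) to \(E_i\) is symmetric by \eqref{eq:skew}, and
\eqref{eq:II-mixed} gives
\begin{equation}\label{eq:B-mixed}
B^\lambda(X,Y)=(\lambda_i-\lambda)\varphi(X,Y)
\qquad(X\in E_i,\ Y\in E_i^\perp).
\end{equation}
Differentiating \(\langle\be(W),\by_a\rangle=0\) shows that
\(\II(X,W)-(X,W)\bz(\lambda_i)\in\cL\) for \(X\in E_i\). Hence, for
\(X\in E_i\), \(Y\in E_j\) and arbitrary \(i,j,W,W'\),
\begin{equation}\label{eq:product}
\langle\II(X,W),\II(Y,W')\rangle
=(X,W)B^{\lambda_i}(Y,W')+(Y,W')B^{\lambda_j}(X,W).
\end{equation}
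The inner products among the \(\by_a\) and \(\bz_a\) are constant, so
\(D^\perp\bz(\lambda)=\tau\,(\by_1-\lambda\by_0)\) for a \(1\)-form
\(\tau\). Pairing \eqref{eq:codazzi-II} with \(\bz(\lambda)\) now gives
\begin{equation}\label{eq:codazzi-B}
\begin{aligned}
&(D_XB^\lambda)(Y,W)-(D_YB^\lambda)(X,W)\\
&\qquad=\tau(Y)\bigl((A-\lambda)X,W\bigr)-\tau(X)\bigl((A-\lambda)Y,W\bigr).
\end{aligned}
\end{equation}

\subsection{Identities along a leaf}\label{subsec:leaf}

Fix \(i\), and let \((e_a)\) be an orthonormal basis of \(E_i\). Define
endomorphisms of \(E_i^\perp\) by
\[
C=(A-\lambda_i)^{-1},\qquad P_X=D_XC=-CT_XC\quad(X\in E_i),\qquad
(\Phi Y,W)=B^{\lambda_i}(CY,W).
\]
The eigenvalues of \(C\) are \(c_j=(\lambda_j-\lambda_i)^{-1}\), \(j\ne i\).
The diagonal blocks of \(P_X\) vanish. By \eqref{eq:B-mixed}, the
off-diagonal blocks of \(\Phi\) are the \(\varphi_{jk}\), so \(\Phi\) is
symmetric. We denote trace-free parts by \(C^\circ\) and \(\Phi^\circ\).
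On \(E_i\), write
\[
B_i^\lambda=S+(\lambda-\lambda_i)S',\qquad J_i=\tr S.
\]
For \(X\in E_i\), \(Y\in E_j\), \(W\in E_k\), with \(i,j,k\) distinct, put
\[
\Theta^\lambda(X,Y,W)=
\frac{T(B_i^\lambda X,Y,W)}{(\lambda_i-\lambda_j)(\lambda_i-\lambda_k)}
+\frac{T(X,B_j^\lambda Y,W)}{(\lambda_j-\lambda_i)(\lambda_j-\lambda_k)}
+\frac{T(X,Y,B_k^\lambda W)}{(\lambda_k-\lambda_i)(\lambda_k-\lambda_j)}.
\]
This expression is symmetric in its three arguments and affine in
\(\lambda\).

\begin{lemma}\label{lem:leaf}
For \(X,X'\in E_i\) and \(Y\in E_i^\perp\), one has
\begin{align}
D^2_{X',X}C&=-S(X,X')C-S'(X,X')-(X,X')\Phi\label{eq:hess-full}\\
&=-S(X,X')C^\circ-(X,X')\Phi^\circ,\label{eq:hess}\\
D_X\Phi^\circ&=P_{SX},\label{eq:DPhi}\\
D_YJ_i&=\textstyle\sum_a(D_{e_a}\varphi)(e_a,C^{-1}Y).\label{eq:DJ}
\end{align}
If \(Y\in E_j\), \(W\in E_k\), and \(i,j,k\) are distinct, then
\begin{equation}\label{eq:Dphi}
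(D_X\varphi)(Y,W)=-\Theta^{\lambda_i}(X,Y,W).
\end{equation}
\end{lemma}
\begin{proof}
We may take \(Y\in E_j\), \(j\ne i\). Let \(W\in E_i^\perp\), and write
\(B=B^{\lambda_i}\). By \eqref{eq:Gamma}, the \(E_i^\perp\)-component of
\(\nabla_YX\) is \(-CT_XY\). Differentiating \(T(X',X,\cdot)=0\) therefore
gives
\[
(D_YT)(X',X,W)=\bigl((T_XCT_{X'}+T_{X'}CT_X)Y,W\bigr).
\]
The Ricci identity for \(A\), together with \eqref{eq:gauss} and
\eqref{eq:product}, gives
\[
\begin{aligned}
&(D_{X'}T)(Y,X,W)-(D_YT)(X',X,W)=-\bigl(R(X',Y)X,C^{-1}W\bigr)\\
&\qquad=(X,X')B(Y,C^{-1}W)+B^{\lambda_j}(X,X')(Y,C^{-1}W).
\end{aligned}
\]
Substitute these formulas into the derivative of \(P_X=-CT_XC\). The terms
quadratic in \(T\) cancel, and there remains
\begin{equation}\label{eq:hess-raw}
\bigl((D^2_{X',X}C)Y,W\bigr)=-(X,X')B(CY,W)-c_jB^{\lambda_j}(X,X')(Y,W).
\end{equation}
This is \eqref{eq:hess-full}. Since \(\tr C\) is constant, \eqref{eq:hess}
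follows.

By \eqref{eq:B-mixed}, we have \(B(X,W)=0\). Differentiating this block in
the direction \(Y\) gives
\[
(D_YB)(X,W)=(\Phi T_XY,W)-(CT_{SX}Y,W).
\]
On \(E_i^\perp\) we have \(B(Y,W)=(\Phi C^{-1}Y,W)\), so
\[
(D_XB)(Y,W)=\bigl((D_X\Phi)C^{-1}Y,W\bigr)+(\Phi T_XY,W).
\]
Equation \eqref{eq:codazzi-B} yields \(D_X\Phi=P_{SX}-\tau(X)\), which
proves \eqref{eq:DPhi}.

Next, \eqref{eq:codazzi-B} gives \((D_YB)(e_a,e_a)=(D_{e_a}B)(Y,e_a)\).
Since \(B(X,Y)=0\) and \(B(Y,X)=\varphi(C^{-1}Y,X)\), the sums of the two
sides over \(a\) are
\[
D_YJ_i+\sum_a\varphi(T_{e_a}Y,e_a)
\quad\text{and}\quad
\sum_a(D_{e_a}\varphi)(C^{-1}Y,e_a)+\sum_a\varphi(T_{e_a}Y,e_a).
\]
This proves \eqref{eq:DJ}. Finally, on \(E_i^\perp\) we have
\(\varphi=\Phi-\sum_{j\ne i}c_jB_j^{\lambda_i}\Pi_j\). By \eqref{eq:DPhi}
and \eqref{eq:Gamma}, the left side of \eqref{eq:Dphi} equals
\[
-c_jc_kT(SX,Y,W)
+\frac{c_jT(X,B_j^{\lambda_i}Y,W)}{\lambda_k-\lambda_j}
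+\frac{c_kT(X,Y,B_k^{\lambda_i}W)}{\lambda_j-\lambda_k}
=-\Theta^{\lambda_i}(X,Y,W).\qedhere
\]
\end{proof}

\subsection{Trace identities}

Keeping the notation above, put
\begin{equation}\label{eq:U}
q_i=\tr\bigl((C^\circ)^2\bigr),\qquad \alpha_i=\tr(C^\circ\Phi),\qquad
U_i=\sum_a\tr(P_{e_a}^2)=2\sum_{j<k}c_j^2c_k^2|T_{ijk}|^2.
\end{equation}
In such sums, \(j\) and \(k\) are different from \(i\). The number \(q_i\)
is a positive constant, and \(J_i,\alpha_i,U_i\) have weight \(-2\). For a
weighted function \(u\), put
\[
D_iu=Du\circ\Pi_i,\qquad \Delta_iu=\dv(D_iu),
\]
where \(\dv\) is the trace of \(D\) over the first two arguments. Every
\(E_j\) is parallel along itself, so \(\dv\Pi_i=0\) and
\(\Delta_iu=\sum_aD^2_{e_a,e_a}u\).

\begin{lemma}\label{lem:first-order}
For \(X\in E_i\), one has \(D_XU_i=-2\tr(\Phi P_X)\). Moreover,
\begin{gather}
D_i\alpha_i=-\tfrac12D_iU_i,\qquad
q_iD_iJ_i=\tfrac{m_i+2}{2}D_iU_i,\label{eq:leaf-gradients}\\
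nU_i=m_i\sum_{j\ne i}(n-m_i-m_j)c_j^2J_j+(n-m_i)q_iJ_i.\label{eq:UJ}
\end{gather}
\end{lemma}
\begin{proof}
We have \(\tr(C^\circ P_X)=0\). Differentiating this and using
\eqref{eq:hess}, we obtain
\begin{equation}\label{eq:PP}
\tr(P_XP_{X'})=q_iS(X,X')+\alpha_i\,(X,X'),\qquad U_i=q_iJ_i+m_i\alpha_i.
\end{equation}
Equations \eqref{eq:hess} and \eqref{eq:DPhi} give
\(D_XU_i=-2\tr(\Phi P_X)\) and \(D_X\alpha_i=\tr(\Phi P_X)\). This proves
\eqref{eq:leaf-gradients}.

Write \(\tr B_j^\lambda=J_j+(\lambda-\lambda_j)J_j'\). The full trace of
\eqref{eq:hess-raw}, with \(j\) in the role of \(i\), is
\begin{equation}\label{eq:cartan}
-nJ_j'=-m_j\sum_{k=1}^gJ_k'
+\sum_{k\ne j}\frac{m_kJ_j+m_jJ_k}{\lambda_k-\lambda_j}.
\end{equation}
Let \(\bar c=\tr C/(n-m_i)\). Then
\(\alpha_i=\sum_{j\ne i}(c_j-\bar c)(c_jJ_j-J_j')\). Substitute
\eqref{eq:cartan} into \(n\alpha_i\). The first term on the right of
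\eqref{eq:cartan} contributes zero, since \(\sum_{j\ne i}m_j(c_j-\bar c)=0\).
The terms of the last sum with \(k=i\) contribute
\[
-m_i\sum_{j\ne i}(c_j-\bar c)c_jJ_j-q_iJ_i.
\]
Since \((c_j-c_k)/(\lambda_k-\lambda_j)=c_jc_k\), the remaining terms
contribute
\[
\sum_{j<k}c_jc_k(m_kJ_j+m_jJ_k)
=\sum_{j\ne i}\bigl((n-m_i)\bar c-m_jc_j\bigr)c_jJ_j.
\]
Thus \(n\alpha_i=\sum_{j\ne i}(n-m_i-m_j)c_j^2J_j-q_iJ_i\), and
\eqref{eq:UJ} follows from \eqref{eq:PP}.
\end{proof}

Let \(\nabla^0\) be the Levi-Civita connection of the metric, with
divergence \(\dv^0\). Then
\(\nabla_XY=\nabla^0_XY-\mu(X)Y-\mu(Y)X+(X,Y)\mu^\sharp\). For a
\(1\)-form \(\beta\) and a \(2\)-form \(\omega\) of weight \(w\), this gives
\begin{equation}\label{eq:div}
\dv\beta=\dv^0\beta-(n-2+w)\beta(\mu^\sharp),\qquad
\dv\omega=\dv^0\omega-(n-4+w)\omega(\mu^\sharp,\cdot).
\end{equation}
If \(\omega\) has weight zero, then \(\dv\omega\) has weight \(-2\). Since
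\(\dv^0\dv^0\omega=0\), we obtain, in any orthonormal frame of \(TM\),
\begin{equation}\label{eq:divdiv}
\dv\dv\omega=\frac{n-4}{2}\sum_{r,s}F_{rs}\omega_{rs}.
\end{equation}

\begin{proposition}\label{prop:laplace}
For every \(i\), one has
\begin{gather}
\Delta_iU_i=4\sum_{j<k}
\Bigl(m_i|\varphi_{jk}|^2-c_jc_k\bigl(\Theta^{\lambda_i},T_{ijk}\bigr)\Bigr),
\label{eq:DeltaU}\\
\sum_{j\ne i}c_j^2\bigl(\Delta_jJ_i+\Delta_iJ_j\bigr)+\tfrac12\Delta_iU_i
=-(n-4)\sum_{j\ne i}|\varphi_{ij}|^2.\label{eq:DeltaJ}
\end{gather}
Moreover,
\begin{equation}\label{eq:bochner}
\sum_{i=1}^g\Delta_iU_i=4\sum_{1\le j<k\le g}(n-m_j-m_k)|\varphi_{jk}|^2.
\end{equation}
\end{proposition}
\begin{proof}
Since \(P_X\) is off-diagonal, \(D_XU_i=-2\tr(\varphi P_X)\), with
\(\varphi\) restricted to \(E_i^\perp\). Differentiate along \(E_i\) and
take the trace. Equations \eqref{eq:hess} and \eqref{eq:Dphi} give the two
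terms of \eqref{eq:DeltaU}. Now sum over \(i\). The terms involving
\(\Theta\) which belong to a fixed triple \(\{i,j,k\}\) add up to a multiple
of the second divided difference of
\(\lambda\mapsto(\Theta^\lambda,T_{ijk})\) at
\(\lambda_i,\lambda_j,\lambda_k\). This function is affine, so they cancel.
This proves \eqref{eq:bochner}.

For \eqref{eq:DeltaJ}, let \(\omega\) be the \(2\)-form which vanishes on
\(E_i\times E_i\) and \(E_i^\perp\times E_i^\perp\) and satisfies
\(\omega(X,Y)=\varphi(X,CY)\) for \(X\in E_i\), \(Y\in E_i^\perp\). By
\eqref{eq:divdiv}, the right side of \eqref{eq:DeltaJ} is \(\dv\dv\omega\).
Let \((f_b)\) be an orthonormal basis of \(E_i^\perp\) consisting of
eigenvectors of \(A\). For \(Y\in E_i^\perp\), equation \eqref{eq:Gamma}
gives
\[
\begin{aligned}
\sum_a(D_{e_a}\omega)(e_a,Y)
&=\sum_a(D_{e_a}\varphi)(e_a,CY)+\sum_a\varphi(e_a,P_{e_a}Y),\\
\sum_b(D_{f_b}\omega)(f_b,Y)
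&=-\sum_b\omega(f_b,\Pi_i\nabla_{f_b}Y)=\sum_a\varphi(e_a,CT_{e_a}CY).
\end{aligned}
\]
The last terms of the two lines cancel. By \eqref{eq:DJ}, we conclude that
\((\dv\omega)(Y)=c_j^2D_YJ_i\) for \(Y\in E_j\). For \(X\in E_i\) and
\(f_b\in E_j\), we have \((D_{e_a}\omega)(e_a,X)=0\) and
\[
(D_{f_b}\omega)(f_b,X)=-c_j(D_{f_b}\varphi)(f_b,X)+\varphi(Cf_b,CT_Xf_b).
\]
Sum over \(b\), and apply \eqref{eq:DJ} with \(i\) and \(j\) interchanged.
This gives
\[
(\dv\omega)(X)=\sum_{j\ne i}c_j^2D_XJ_j-\tr(\varphi P_X)
=D_X\Bigl(\sum_{j\ne i}c_j^2J_j+\tfrac12U_i\Bigr).
\]
Taking the divergence once more proves \eqref{eq:DeltaJ}.
\end{proof}

By \eqref{eq:div}, the divergence of a \(1\)-form of weight \(2-n\) has
integral zero. Hence, if \(u\) is smooth of weight \(-2\) and \(f\) is
Lipschitz of weight \(4-n\), then
\begin{equation}\label{eq:parts}
\int_Mf\,\Delta_iu=-\int_M(D_if,D_iu).
\end{equation}
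We write \(u_+=\max(u,0)\).

\begin{lemma}\label{lem:subharmonic}
Let \(u\) be a smooth function of weight \(-2\) which is positive somewhere.
Then \(\varphi=0\) in each of the following cases:
\begin{enumerate}
\item \(Du=0\) on the set \(\{u>0\}\);
\item \(n\ge6\), and \(\sum_iw_i\Delta_iu\ge0\) for some constants \(w_i>0\).
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), the form \(d\log u=-2\mu\) is bounded on \(\{u>0\}\). This open
set is therefore closed, and it equals \(M\). Thus \(\mu\) is exact and
\(F=0\). In case (ii), put \(p=(n-4)/2\ge1\). Equation \eqref{eq:parts} with
\(f=u_+^p\) gives
\[
0\le-p\int_{\{u>0\}}u^{p-1}\sum_iw_i|D_iu|^2,
\]
so (i) applies.
\end{proof}

\subsection{Reduction to the vanishing of the obstruction form}

\begin{theorem}\label{thm:reduction}
If \(\varphi=0\), then \(M\) is Lie equivalent to an isoparametric
hypersurface.
\end{theorem}
\begin{proof}
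Equation \eqref{eq:DJ} and Lemma~\ref{lem:first-order} give \(DJ_i=0\) and
\(D_i\alpha_i=0\). Fix a leaf of \(E_i\), and scale the frame so that
\(\mu\) vanishes along it. Then \(D\) restricts to the Levi-Civita
connection of the leaf. By \eqref{eq:hess}, the form \(\tr(P_XP_{X'})\) is
parallel on the leaf, and so is \(S\) by \eqref{eq:PP}. A sphere is not a
product, so the de Rham theorem shows that \(S\) is a multiple of the
metric. The same holds for \(S'\), by the trace of \eqref{eq:hess-full} over
\(E_i^\perp\). Together with \eqref{eq:II-mixed}, this gives sections
\(H_i\) of \(\cN\) such that
\[
\II(X,W)=(X,W)H_i\qquad(X\in E_i,\ W\in TM).
\]
We have \(\langle H_i,K_j\rangle=\lambda_j-\lambda_i\). Equation
\eqref{eq:product} and the trace of \eqref{eq:hess-raw} give
\begin{equation}\label{eq:H}
\langle H_i,H_i\rangle=\frac{2J_i}{m_i},\qquad
\sum_{j\ne i}\frac{m_j\langle H_i,H_j\rangle}{\lambda_j-\lambda_i}=0.
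\end{equation}

We claim that \(D^\perp H_i=0\). In the directions of \(E_i^\perp\), this
follows from \eqref{eq:codazzi-II}. Let \(X\in E_i\). The vector
\(D_X^\perp H_i\) is orthogonal to all \(K_j\) and to \(H_i\), so it equals
\(\varepsilon K_i\) for some \(\varepsilon\). Differentiating the second
equation of \eqref{eq:H} gives \((n-m_i)\varepsilon=0\), proving the claim.

For any section \(\eta\) of \(\cN\) with \(D^\perp\eta=0\), one has
\begin{equation}\label{eq:weingarten}
D_X\eta=-\langle\eta,H_j\rangle\be(X)\qquad(X\in E_j).
\end{equation}
If \(J_1=0\), then \(\by_0'''=0\) and \(\by_0'\ne0\) along every
nonconstant geodesic of a leaf of \(E_1\), scaled as above. This is
impossible, since the leaf is compact. As \(DJ_1=0\), the function \(J_1\)
has no zeros, and \(\mu=-\frac12d\log|J_1|\). We may therefore scale the
frame so that \(\mu=0\) on \(M\).

Let \(\cP\) be the real span of the \(V\)-valued functions
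\(\by_0,\by_1,H_1,\dots,H_g\). These are parallel sections of \(\cN\), so
\(\cP\) embeds isometrically in each fiber of \(\cN\). By
\eqref{eq:weingarten}, the Laplace--Beltrami operator acts on \(\cP\) by
\[
\Delta\eta=-\sum_jm_j\langle\eta,H_j\rangle H_j.
\]
Since \(M\) is compact, \(\cP=\cP_0\oplus\cP_+\), where \(\cP_0\) consists
of constant functions and \(\cP_+\) is a sum of eigenspaces with eigenvalues
\(-\Lambda<0\). The displayed operator is self-adjoint for
\(\langle\ ,\ \rangle\), so distinct eigenspaces are orthogonal. A nonzero
eigenvector with \(\Lambda>0\) satisfies
\[
\Lambda\langle\eta,\eta\rangle=\sum_jm_j\langle\eta,H_j\rangle^2>0.
\]
Hence \(\cP_+\) is positive definite.

Let \(\eta\) be a nonzero constant combination of \(\by_0\) and \(\by_1\).
It is null, and it is nonconstant by \eqref{eq:exact}. Its
\(\cP_0\)-component is therefore timelike. These components span a fixed
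negative definite plane in \(V\), and the orthogonal projection of each
\(\eta\) to that plane is constant. Apply an element of \(O(V)\) which takes
the plane to \(\R^2\). Then \(\cL\) is spanned by two constant combinations
of \(\by_0,\by_1\) of the form \((x',1,0)\) and \((\xi',0,1)\). After a
rotation of \(\R^2\), the first is proportional to no \(K_i\). Thus \(x'\)
is an immersion into \(S^{n+1}\) with unit normal \(\xi'\). Each \(K_i\) is
a constant combination of these two vectors, so the principal curvatures of
\(x'\) are constant.
\end{proof}

\begin{remark}
The last paragraph of the proof is a form of Cecil's criterion
\cite{Cecil90}, which detects isoparametric hypersurfaces by a fixed
timelike line. Frames adapted to a constant Lie curvature are also the
starting point of \cite{CJ00,CCJ07a}. The second equation of \eqref{eq:H}
is Cartan's identity. For the integrability conditions of Riemannian
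Codazzi tensors, see \cite{DS83}. Integration by parts at the critical
weight, as in \eqref{eq:parts}, is standard in Weyl geometry; see
\cite{Ga84}.
\end{remark}

\subsection{The isoparametric values}\label{subsec:values}

Suppose now that the Lie curvatures are those of an isoparametric
hypersurface, and that \(m_{i+2}=m_i\), with indices modulo \(g\). We may
take
\[
\lambda_i=\cot\theta_i,\qquad \theta_i=\frac{(2i-1)\pi}{2g}.
\]
Put \(s_i=\sin^2\theta_i\), \(u_i=s_iJ_i\), and
\(a_{ij}=\sin^{-2}(\theta_i-\theta_j)\) for \(i\ne j\). In the notation of
Subsection~\ref{subsec:leaf},
\begin{equation}\label{eq:trig}
c_j^2=s_is_ja_{ij},\qquad C^\circ|_{E_j}=s_i\cot(\theta_i-\theta_j).
\end{equation}

\begin{corollary}\label{cor:equal}
Suppose that all multiplicities equal \(m\). Put
\[
q=m\sum_{j=1}^{g-1}\cot^2\frac{j\pi}{g},\qquad
a_{ii}=\frac{(2-m)q}{(m+2)(n-2m)}.
\]
Then \(\sum_iU_i/s_i\) is a positive constant multiple of \(\sum_iu_i\), and
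for every \(i\),
\begin{gather}
\sum_{j\ne i}a_{ij}D_iu_j=-\frac{(n-m-2)q}{(m+2)(n-2m)}D_iu_i,
\label{eq:constraint}\\
\sum_{j=1}^ga_{ij}s_j\Delta_ju_i=-(n-4)\sum_{j\ne i}|\varphi_{ij}|^2.
\label{eq:scalar}
\end{gather}
\end{corollary}
\begin{proof}
We have \(q_i=s_i^2q\), so \eqref{eq:UJ} reads
\[
\frac{nU_i}{s_i}=m(n-2m)\sum_{j\ne i}a_{ij}u_j+(n-m)qu_i.
\]
Summing over \(i\) proves the first assertion. By
\eqref{eq:leaf-gradients}, we have \(D_iU_i/s_i=2qD_iu_i/(m+2)\). Applying
\(D_i\) to the displayed equation gives \eqref{eq:constraint}. Substituting
these two relations into \eqref{eq:DeltaJ} gives \eqref{eq:scalar}.
\end{proof}

\section{The case of four principal curvatures}\label{sec:four}

Let \(g=4\). We use the following known results on compact connected
embedded proper Dupin hypersurfaces.
\begin{enumerate}[label=\textup{(\alph*)}]
\item One has \(m_1=m_3\) and \(m_2=m_4\) \cite{Th83}; see also \cite{CR15}.
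\item The pair \(m_1,m_2\) is the pair of multiplicities of an isoparametric
hypersurface. In particular, if \(m_1=m_2\), then \(m_1\in\{1,2\}\)
\cite{Stolz99}.
\item If the Lie curvature is constant, then it has the isoparametric value,
which is \(\frac12\) in the usual ordering \cite[p.~252]{Mi89a}.
\item The hypersurface is real analytic \cite{CCJ08}.
\end{enumerate}
By (a) and (c), Subsection~\ref{subsec:values} applies.

\subsection{A cubic identity}

Fix \(i\). By \eqref{eq:trig}, the operator \(C^\circ\) has kernel
\(E_{i+2}\) and satisfies \((C^\circ)^3=s_i^2C^\circ\). We differentiate the
spectral projection onto this kernel.

\begin{lemma}\label{lem:cubic}
Let \(X\in E_i\) and \(W\in E_{i+2}\).
\begin{enumerate}
\item There is a function \(\kappa_i\) on \(M\) such that
\[
s_{i+1}|\Pi_{i+1}T_XW|^2-s_{i-1}|\Pi_{i-1}T_XW|^2=\kappa_i|X|^2|W|^2.
\]
\item For fixed \(W\), there is a linear form \(\ell\) on \(E_i\), vanishing
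on \(\{X:T_XW=0\}\), such that
\[
T(X,\Pi_{i+1}T_XW,\Pi_{i-1}T_XW)=|X|^2\ell(X).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write \(\Pi=\Pi_{i+2}\), \(P=P_X\), and \(G=C^\circ/s_i^2\). Extend \(X\) as
the velocity of a \(\nabla\)-geodesic in the leaf. We have
\[
\Pi P\Pi=0,\qquad D_X\Pi=-GP\Pi-\Pi PG.
\]
Differentiate the first equation and multiply by \(\Pi\) on both sides. By
\eqref{eq:hess},
\begin{equation}\label{eq:second}
2\Pi PGP\Pi=-|X|^2\Pi\Phi^\circ\Pi.
\end{equation}
By \eqref{eq:trig}, the number \((GPW,PW)\) is a nonzero constant multiple
of the left side of (i). That side is therefore \(|X|^2\) times a quadratic
form in \(W\). Interchanging \(i\) and \(i+2\) shows that it is also
\(|W|^2\) times a quadratic form in \(X\). This proves (i).

The eigenvalues of \(G\) on \(E_{i+1}\) and \(E_{i-1}\) are opposite, and
\(P\) is off-diagonal. Hence \((1-\Pi)(D_XG)(1-\Pi)=-GPG\). Differentiate
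\eqref{eq:second} and multiply by \(\Pi\) on both sides. With
\(Q=\Pi(PG\Phi^\circ+\Phi^\circ GP)\Pi\), equations \eqref{eq:hess} and
\eqref{eq:DPhi} give
\[
-6\Pi PGPGP\Pi-2|X|^2Q=|X|^2Q.
\]
Evaluating on \(W\), we obtain \((PGPW,GPW)=-|X|^2(GPW,\Phi^\circ W)\). The
left side is a nonzero constant multiple of the left side of (ii), and
\(GPW\) depends linearly on \(T_XW\). This proves (ii).
\end{proof}

\subsection{Unequal multiplicities}

In this subsection, \(m_1\ne m_2\). Only the cyclic order of the indices
matters, so we may assume that \(m_1=m_3<m_2=m_4\).

\begin{lemma}\label{lem:degree}
The function \(\kappa_2\) vanishes. At every point where \(\kappa_1\ne0\),
one has \(T_{124}=T_{234}=0\).
\end{lemma}
\begin{proof}
Fix a nonzero \(W\in E_4\), and consider the linear maps
\[
L_j:E_2\longrightarrow E_j,\qquad L_jY=\Pi_jT_YW\qquad(j=1,3).
\]
Both have nonzero kernel, since \(m_2>m_1\). Lemma~\ref{lem:cubic}(i) gives
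\(s_3|L_3Y|^2-s_1|L_1Y|^2=\kappa_2|Y|^2|W|^2\). Evaluating on the two
kernels shows that \(\kappa_2=0\). Thus \(L_1\) and \(L_3\) have the same
kernel \(N\ne0\).

Suppose that \(\kappa_1>0\); if \(\kappa_1<0\), interchange the roles of
\(E_2\) and \(E_4\). By Lemma~\ref{lem:cubic}(i),
\begin{equation}\label{eq:nonsingular}
\Pi_2T_XZ\ne0\qquad(0\ne X\in E_1,\ 0\ne Z\in E_3).
\end{equation}
Let \(N'\) be the orthogonal complement of \(N\) in \(E_2\), and define a
quadratic map
\[
\Psi:N'\longrightarrow E_2,\qquad \Psi(Y)=\Pi_2T_{L_1Y}L_3Y.
\]
For \(Y\in N'\) and \(0\ne Y_0\in N\), Lemma~\ref{lem:cubic}(ii) gives
\[
(Y+tY_0,\Psi(Y))=\bigl(|Y|^2+t^2|Y_0|^2\bigr)\ell(Y)\qquad(t\in\R).
\]
The coefficient of \(t^2\) shows that \(\ell(Y)=0\). The other two
coefficients then show that \(\Psi(Y)\in N'\) and \(\Psi(Y)\perp Y\). By
\eqref{eq:nonsingular}, we have \(\Psi(Y)\ne0\) for \(Y\ne0\).

If \(N'\ne0\), then \(\dim N'\ge2\), and \(\Psi/|\Psi|\) maps the unit
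sphere of \(N'\) to itself. This map is homotopic to the identity, because
\(\Psi(Y)\perp Y\). Its degree is even, because \(\Psi(-Y)=\Psi(Y)\). This
contradiction shows that \(N=E_2\). Since \(W\) was arbitrary, the lemma
follows.
\end{proof}

\begin{proposition}\label{prop:unequal}
If \(m_1\ne m_2\), then \(\varphi=0\).
\end{proposition}
\begin{proof}
Suppose first that \(\kappa_1\) vanishes identically. Put
\(t_{ijk}=s_is_js_k|T_{ijk}|^2\). Taking traces in
Lemma~\ref{lem:cubic}(i) gives \(t_{123}=t_{134}\) and \(t_{124}=t_{234}\).
By \eqref{eq:U} and \eqref{eq:trig},
\[
\frac{U_i}{s_i}=2\sum_{j<k}a_{ij}a_{ik}t_{ijk}=8(t_{123}+t_{124})
\]
for every \(i\). Call this nonnegative function \(u\). Then
\eqref{eq:bochner} becomes
\[
\sum_is_i\Delta_iu=4\sum_{j<k}(n-m_j-m_k)|\varphi_{jk}|^2\ge0.
\]
If \(u=0\), this gives \(\varphi=0\). Otherwise
Lemma~\ref{lem:subharmonic}(ii) applies, since \(n\ge6\).

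Suppose now that \(\kappa_1\ne0\) somewhere. By Lemma~\ref{lem:degree}, the
tensors \(T_{124}\) and \(T_{234}\) vanish on a nonempty open set. They are
analytic by (d), so they vanish on \(M\). By \eqref{eq:Gamma}, the bundle
\(E_4\) is parallel along \(E_2\). For \(i=2\), the operators \(P_X\) and
\(D^2_{X,X}C\) therefore vanish on \(E_4\), and \eqref{eq:hess} gives
\(\varphi_{14}=\varphi_{34}=0\). In the same way, \(i=4\) gives
\(\varphi_{12}=\varphi_{23}=0\).

Next take \(i=1\), so that \(\Pi_2P_X\Pi_4=0\). We have
\(\Pi_j(D_X\Pi_j)\Pi_k=\Pi_jP_X\Pi_k/(c_j-c_k)\) for \(j\ne k\).
Differentiating the vanishing block and using \eqref{eq:hess}, we obtain
\[
|X|^2\,\Pi_2\Phi\Pi_4
=\Bigl(\frac1{c_2-c_3}+\frac1{c_4-c_3}\Bigr)\Pi_2P_X\Pi_3P_X\Pi_4.
\]
The coefficient on the right is zero, since \(c_2+c_4=2c_3\) by
\eqref{eq:trig}. Hence \(\varphi_{24}=0\).

Thus \(\varphi\) vanishes on \(E_1^\perp\times E_1^\perp\) and on
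\(E_3^\perp\times E_3^\perp\). By \eqref{eq:Dphi}, both
\(\Theta^{\lambda_1}\) and \(\Theta^{\lambda_3}\) vanish on
\(E_1\times E_2\times E_3\). So does \(\Theta^{\lambda_2}\), because
\(\Theta^\lambda\) is affine in \(\lambda\). Equation \eqref{eq:DeltaU}
reduces to
\[
\Delta_2U_2=4m_2|\varphi_{13}|^2.
\]
Scale the frame so that \(\mu\) vanishes along a given leaf of \(E_2\). Then
\(\Delta_2\) is the Laplace--Beltrami operator of this compact leaf.
Integrating over it gives \(\varphi_{13}=0\).
\end{proof}

\subsection{Equal multiplicities}

\begin{proposition}\label{prop:equal}
If \(m_1=m_2\), then \(\varphi=0\).
\end{proposition}
\begin{proof}
By (b), the common multiplicity \(m\) is one or two. If \(m=1\), then
\(n=4\). We may take \(f=1\) in \eqref{eq:parts}, and integrating
\eqref{eq:bochner} gives \(\varphi=0\).

Let \(m=2\). In Corollary~\ref{cor:equal}, we have \(n=8\), \(q=4\),
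\(a_{ii}=0\), \(a_{i,i\pm1}=2\), and \(a_{i,i+2}=1\). Put
\[
v=u_1+u_3+2(u_2+u_4),\qquad v'=2(u_1+u_3)+u_2+u_4.
\]
Equation \eqref{eq:constraint} says that \(D_1v=D_3v=0\) and
\(D_2v'=D_4v'=0\). Since \(3(u_1+u_3)=2v'-v\), the sum of the equations
\eqref{eq:scalar} for \(i=1,3\) gives
\[
-\tfrac23(s_2\Delta_2v+s_4\Delta_4v)+s_3\Delta_3u_1+s_1\Delta_1u_3\le0.
\]
Multiply by \(v_+^2\), which has weight \(4-n\), and apply
\eqref{eq:parts}. The last two terms contribute zero, and we obtain
\[
\int_Mv_+\bigl(s_2|D_2v|^2+s_4|D_4v|^2\bigr)\le0.
\]
Hence \(Dv=0\) on \(\{v>0\}\). By symmetry, \(Dv'=0\) on \(\{v'>0\}\). If
either set is nonempty, Lemma~\ref{lem:subharmonic}(i) gives \(\varphi=0\).
Otherwise \(3\sum_iu_i=v+v'\le0\). By Corollary~\ref{cor:equal}, all the
nonnegative functions \(U_i\) then vanish, and \eqref{eq:bochner} gives
\(\varphi=0\).
\end{proof}

\begin{theorem}\label{thm:four}
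Let \(M\) be a compact connected proper Dupin hypersurface embedded in
\(S^{n+1}\), with four principal curvatures. Then \(M\) is Lie equivalent
to an isoparametric hypersurface if and only if its Lie curvature is
constant.
\end{theorem}
\begin{proof}
The condition is necessary because the Lie curvature is Lie invariant. If
it holds, then \(\varphi=0\) by Propositions~\ref{prop:unequal}
and~\ref{prop:equal}, and Theorem~\ref{thm:reduction} applies.
\end{proof}

\begin{remark}
When a multiplicity equals one, the results of \cite{CJ00,CCJ07a} are local
and assume irreducibility in place of compactness. Our proof uses
compactness and does not give a local statement. Some such hypothesis is
needed: Cecil \cite{Cecil90} constructed noncompact proper Dupin
hypersurfaces with \(g=4\) and Lie curvature \(\frac12\) which are not Lie
equivalent to open parts of isoparametric hypersurfaces.
\end{remark}

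\section{The case of six principal curvatures}\label{sec:six}

For \(g=n=6\), the test functions in \eqref{eq:parts} have weight \(-2\).
We may therefore take them to be linear combinations of the \(u_i\).

\begin{theorem}\label{thm:six}
Let \(M\) be a compact connected proper Dupin hypersurface embedded in
\(S^7\), with six principal curvatures. Then \(M\) is Lie equivalent to an
isoparametric hypersurface if and only if its Lie curvatures are constant
and equal to those of an isoparametric hypersurface.
\end{theorem}
\begin{proof}
Necessity again follows from Lie invariance. For the converse, it suffices
by Theorem~\ref{thm:reduction} to show that \(\varphi=0\).
Corollary~\ref{cor:equal} applies with \(m=1\), \(q=\frac{20}3\), and
\(a_{ii}=\frac59\). It gives
\begin{equation}\label{eq:six}
\sum_{j=1}^6a_{ij}s_j\Delta_ju_i=-2\sum_{j\ne i}|\varphi_{ij}|^2,\qquad
\sum_{i=1}^6a_{ij}D_ju_i=-\frac{10}{9}D_ju_j.
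\end{equation}
All \(a_{ij}\) are positive. If some \(u_i\) takes a negative value, then
Lemma~\ref{lem:subharmonic}(ii), applied to \(-u_i\), gives \(\varphi=0\).
We may thus assume that every \(u_i\) is nonnegative.

Put \(u=\sum_iu_i\). Multiply the first equation of \eqref{eq:six} by
\(u-u_i\ge0\), sum over \(i\), and apply \eqref{eq:parts}. This gives
\[
\sum_js_j\int_MQ_j\le0,\qquad
Q_j=\sum_ia_{ij}\bigl(D_ju_i-D_ju,\ D_ju_i\bigr).
\]
Use the second equation of \eqref{eq:six} and the identity
\(\sum_{i\ne j}a_{ij}^{-1}=3\) to write
\[
\begin{aligned}
Q_j&=\sum_{i\ne j}a_{ij}|D_ju_i|^2
+\frac{10}9\sum_{i\ne j}(D_ju_i,D_ju_j)+\frac53|D_ju_j|^2\\
&=\sum_{i\ne j}a_{ij}\Bigl|D_ju_i+\frac{5}{9a_{ij}}D_ju_j\Bigr|^2
+\frac{20}{27}|D_ju_j|^2.
\end{aligned}
\]
Hence \(D_ju_i=0\) for all \(i\) and \(j\). The first equation of
\eqref{eq:six} now gives \(\varphi=0\).
\end{proof}

\begin{remark}
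For \(g=6\) and \(m=2\), Corollary~\ref{cor:equal} remains valid, but the
test functions must have weight \(-8\). We have not found a choice for which
the resulting quadratic form has a sign, and this case is left open.
\end{remark}

\end{document}
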